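\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]

\newcommand{\BR}{\mathbb{R}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\Step}[1]{\smallskip\noindent\emph{Step #1.}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Minimizing solutions beyond two dimensions]{Classification of minimizing solutions to a multi-phase Allen-Cahn system beyond two dimensions}
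\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider entire minimizers $u:\BR^n\to\{u\in\BR^N:\sum_iu_i=1\}$ of the Allen-Cahn functional with the $N$-well potential
\[
W(u)=\frac12|u|^4-\frac23\sum_{i=1}^Nu_i^3+\frac16 .
\]
For $n\le3$ and every $N$, we prove that the minimizers are exactly the maps whose nonzero components are
\[
u_i(x)=\frac{e^{p_i\cdot(x-x_0)}}{\sum_je^{p_j\cdot(x-x_0)}},
\]
where the $p_i$ are the vertices of a regular simplex of side $\sqrt2$. These are the constants, the planar layers, the triple junctions and the tetrahedral junctions. In every dimension, the same formula holds as soon as one blow-down limit is the conical partition of a regular simplex. The case $n=2$, $N=3$ is a theorem of Geng. The proof rests on a decay estimate for the defect in a calibration identity.
\end{abstract}

\keywords{Allen-Cahn system, entire minimizing solutions, triple junction, tetrahedral junction, calibration, excess decay}
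\maketitle

\section{Introduction}

Let $n\ge1$, $N\ge2$ and $\BH=\{u\in\BR^N:\sum_iu_i=1\}$. The subject of this paper is the Allen-Cahn system
\begin{equation}\label{EL}
\Delta u-W_u(u)=0,\qquad u:\BR^n\to\BH,
\end{equation}
with energy
\[
J(u,\Om)=\int_\Om\Big(\frac12|\na u|^2+W(u)\Big)\,dx
\]
and quartic potential
\begin{equation}\label{W}
W(u)=\frac12|u|^4-\frac23\sum_{i=1}^Nu_i^3+\frac16 .
\end{equation}
The gradient of $W$ is tangent to $\BH$, so in components \eqref{EL} reads
\begin{equation}\label{ELi}
\Delta u_i=2u_i(|u|^2-u_i),\qquad i=1,\dots,N.
\end{equation}
We record three elementary facts about $W$.
\begin{enumerate}
\item[(P1).] On $\BH$ we have $W=\frac13|\mathrm{diag}(u)-u\otimes u|^2+\frac16(1-|u|^2)^2$. Thus $W\ge0$, and its zeros are the standard basis vectors $a_1,\dots,a_N$. At each of these wells the Hessian of $W|_\BH$ is twice the identity.
\item[(P2).] $W$ is invariant under permutations of the coordinates. Setting one coordinate equal to zero gives the potential \eqref{W} with $N-1$ wells.
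\item[(P3).] Let $N=3$, and let $\hat a_1,\hat a_2,\hat a_3\in\BR^2$ be the cube roots of unity. The substitution $\hat u(x)=\sum_iu_i(\sqrt3x)\hat a_i$ turns $J$ into a constant multiple of the Allen-Cahn functional with the triple-well potential
\[
|\hat u|^4+2\hat u_1\hat u_2^2-\frac23\hat u_1^3-|\hat u|^2+\frac23=\frac92W(u)
\]
studied by Geng \cite{Geng}.
\end{enumerate}

\begin{definition}
An \emph{entire minimizing solution} is a smooth solution $u$ of \eqref{EL} such that $J(u,K)\le J(v,K)$ whenever $K\subset\BR^n$ is bounded and open, $v$ takes values in $\BH$, and $v-u\in H^1_0(K)$.
\end{definition}

No boundedness is assumed. The model solutions are the following.

\begin{definition}
A \emph{regular family} $p=(p_i)_{i\in I}$ consists of a nonempty set $I\subset\{1,\dots,N\}$ and points $p_i\in\BR^n$ with $|p_i-p_j|=\sqrt2$ for $i\ne j$. We set
\begin{equation}\label{Up}
U_p(x)=\sum_{i\in I}\frac{e^{p_i\cdot x}}{\sum_{j\in I}e^{p_j\cdot x}}\,a_i,\qquad
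U_p^\infty=\sum_{i\in I}a_i\mathbf 1_{\{x:\ p_i\cdot x>p_j\cdot x\ \forall j\in I\setminus\{i\}\}}.
\end{equation}
\end{definition}

Necessarily $|I|\le\min\{N,n+1\}$, and $U_p(R\,\cdot)\to U_p^\infty$ in $L^1_{loc}$ as $R\to\infty$. Our first result lists all minimizers up to dimension three.

\begin{theorem}\label{main}
Let $n\le3$ and $N\ge2$. A map $u$ is an entire minimizing solution of \eqref{EL} if and only if $u=U_p(\cdot-x_0)$ for a regular family $p$ and a point $x_0\in\BR^n$. Each minimizer is thus of one of four types.
\begin{itemize}
\item[1.] Constant solution, $|I|=1$.
\item[2.] Two-phase solution, $|I|=2$. It depends on one variable.
\item[3.] Triple-junction solution, $|I|=3$. It depends on two variables, and the $p_i$ form an equilateral triangle.
\item[4.] Tetrahedral-junction solution, $|I|=4$. Here $n=3$, $N\ge4$, and the $p_i$ form a regular tetrahedron.
\end{itemize}
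\end{theorem}

It is deduced from a rigidity theorem that holds in all dimensions.

\begin{theorem}\label{rigid}
Let $n\ge1$, $N\ge2$, and let $p$ be a regular family. Then $U_p$ is an entire minimizing solution. If $u$ is an entire minimizing solution and $u(R_k\,\cdot)\to U_p^\infty$ in $L^1_{loc}(\BR^n)$ along some sequence $R_k\to\infty$, then $u=U_p(\cdot-x_0)$ for some $x_0\in\BR^n$.
\end{theorem}

Let $\sigma=\sqrt2/3$ be the energy of the one-dimensional two-phase solution, and let $B^{n-1}_R$ be a ball of radius $R$ in $\BR^{n-1}$.

\begin{corol}\label{cor}
Let $2\le n\le7$, and let $u$ be an entire minimizing solution with
\[
\limsup_{R\to\infty}\frac{J(u,B_R)}{\sigma|B_R^{n-1}|}\le\frac32 .
\]
Then $u=U_p(\cdot-x_0)$ for a regular family with $|I|\le3$.
\end{corol}

\begin{rmk}
By (P3), the main theorem of \cite{Geng} is the case $n=2$, $N=3$ of Theorem \ref{main}. For $N=2$ the problem is scalar and our results are due to Savin \cite{Savin}.

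Theorem \ref{main} fails for $n\ge8$, even with three wells. Indeed, for $N=3$ one has $W=\sum_iu_i^2(1-u_i)^2$. Hence $(w,1-w,0)$ is minimizing whenever $w$ minimizes the scalar energy with potential $w^2(1-w)^2$, and such $w$ need not be one-dimensional \cite{LWW}.

We do not obtain an unconditional classification for $4\le n\le7$ and $N\ge3$. Theorem \ref{rigid} would give one if all minimizing conical partitions were of the form $U_p^\infty$. We do not know whether this holds for $N=3$. For large $N$ it does not, because of Brakke's hypercube cones \cite{Brakke}.
\end{rmk}

For the scalar equation, the classification of minimizers is the variational form of De Giorgi's conjecture. Savin \cite{Savin} showed that a minimizer with a flat blow-down limit is one-dimensional, which settles the question for $n\le7$. Wang \cite{Wang} gave a second proof, based on an energy excess. Liu-Wang-Wei \cite{LWW} showed that the bound on the dimension is sharp.

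With three or more wells, blow-down limits are minimizing partitions \cite{Baldo}, and singular cones occur already in low dimensions. For equal surface tensions in $\BR^3$, Taylor \cite{Taylor} proved that the cones are the plane, three half-planes meeting at equal angles, and the cone over the edges of a regular tetrahedron. Equivariant solutions asymptotic to the last two were constructed by Bronsard-Gui-Schatzman \cite{BGS} and Gui-Schatzman \cite{GS}; see \cite{AFS} for the general equivariant theory.

Without symmetry, the existence and rigidity results known to us concern the plane. Alikakos-Geng \cite{AG} and Sandier-Sternberg \cite{SS} constructed minimizing triple junctions, and \cite{SS} also proves one-dimensional symmetry of two-phase minimizers. Geng \cite{Geng1,Geng2} determined the asymptotics of triple junctions. Alikakos-Fusco-Geng \cite{AFG} recently constructed planar four-junctions for unequal surface tensions.

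The closest work is \cite{Geng}, which discovered the calibration identity for $n=2$, $N=3$. That paper raises two questions: \emph{is the cylindrical triple junction rigid in higher dimensions, and do other potentials admit such a classification?} Theorem \ref{rigid} with $N=|I|=3$ answers the first, and the family \eqref{W} answers the second. To our knowledge, the case $|I|=4$ also gives the first tetrahedral junction shown to minimize against all compactly supported perturbations.

Neither the potential nor the profiles are new. One has
\[
W=\sum_iu_i^2(1-u_i)^2+4\sum_{i<j<k<l}u_iu_ju_ku_l,
\]
which is the form of the equal-tension multi-phase energies of Boyer-Lapuerta \cite{BL} and Boyer-Minjeaud \cite{BM}. Profiles of the form \eqref{Up} appear as BPS domain-wall junctions in \cite{KS,EKNS}.

We now describe the method. The identity of \cite{Geng} extends to all $n$ and $N$ in the form
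\[
\frac12|\na u|^2+W(u)=Q\big(\na u-\cN(u)\big)+\text{null Lagrangians},
\]
where $Q$ is a positive definite quadratic form and $\cN$ depends on the choice of an orthonormal frame. It is a diffuse version of the paired calibrations of Lawlor-Morgan \cite{LM}. In \cite{Geng} the defect $G=\na u-\cN(u)$ is shown to vanish by means of the fine planar asymptotics of \cite{Geng1,Geng2}. These are not available for $n\ge3$, and a blow-down limit gives only $\int_{B_R}|G|^2=o(R^{n-1})$.

We therefore treat $R^{1-n}\int_{B_R}|G|^2$ as an excess, in the manner of De Giorgi's regularity theory; related functionals appear in \cite{Wang,FM}. We prove that a small excess is halved on a smaller ball, once the frame is rotated. Since the models $U_p$ have exactly zero excess, this estimate has no error term. Iterating it from infinity down to a fixed scale gives $G=0$.

The decay estimate has two ingredients. The first is a regularity result for Jacobi fields on the cone of a regular simplex. For three and four phases such fields were analyzed by Simon \cite{Simon} and Colombo-Edelen-Spolaor \cite{CES}; we give a direct proof for any number of phases. The second is an explicit nonlinear smoothing operator that fixes all positive solutions of $G=0$. Used with a variable radius, as in Schoen-Uhlenbeck \cite{SU}, it produces a competitor that bounds the excess by the limiting Jacobi field. We never need to write the interfaces as graphs or to locate the junctions.

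Section \ref{sec:pre} collects a priori bounds and known facts on blow-down limits. Section \ref{sec:cal} contains the calibration, the explicit solutions and the basic estimates for $G$. Jacobi fields are studied in Section \ref{sec:lin}, and the decay of the excess is proved in Section \ref{sec:decay}. Section \ref{sec:proof} concludes the proofs.

\section{Preliminaries}\label{sec:pre}

In the statements below, constants depend only on $n$ and $N$ unless otherwise indicated.

\subsection{A priori bounds.}

\begin{lemma}\label{lem:apriori}
Let $u$ be an entire solution of \eqref{EL}. Then $u$ is real analytic, $0\le u_i\le1$, each $u_i$ is positive or identically zero, and
\begin{equation}\label{harnack}
|\na u_i|+|\Delta u_i|\le L\,u_i(1-u_i)
\end{equation}
for a constant $L$. If $u$ is minimizing, then
\begin{equation}\label{energy}
J(u,B_r(x))\le Cr^{n-1}\qquad\text{for all }x\in\BR^n,\ r>0.
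\end{equation}
\end{lemma}

\begin{proof}
By \eqref{ELi} and Kato's inequality, $w=\max\{-u_i,0\}$ satisfies $\Delta w\ge2w^2$ in $\BR^n$. The Keller-Osserman theorem (see \cite{Brezis}) gives $w=0$. Hence $0\le u_i\le1$, and $\Delta u_i=V_iu_i$ with $|V_i|\le2$. Harnack's inequality and the interior gradient estimate give the dichotomy and the bound $|\na u_i|+|\Delta u_i|\le Cu_i$. Summing this bound over the other components gives $|\na u_i|+|\Delta u_i|\le C(1-u_i)$, and \eqref{harnack} follows. Analyticity is classical.

For $r\le1$, \eqref{energy} follows from \eqref{harnack}. For $r>1$, compare $u$ with the map that equals $a_1$ in $B_{r-1}(x)$ and interpolates linearly to $u$ in the remaining annulus.
\end{proof}

\begin{rmk}\label{rmk:red}
Two operations preserve minimality. By (P2), a component that vanishes identically may be discarded. By Fubini's theorem, we may add variables on which $u$ does not depend.
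\end{rmk}

\subsection{Blow-down limits.}

We use the density estimate of Alikakos-Fusco \cite{AF}; see also \cite[Chapter 5]{AFS}. Its constant is independent of $u$ by Lemma \ref{lem:apriori}.

\begin{lemma}\label{lem:density}
For $\lambda\in(0,1)$ and $\mu_0>0$ there is $c=c(n,N,\lambda,\mu_0)>0$ with the following property. If $u$ is an entire minimizing solution and $|B_1(x)\cap\{|u-a_i|>\lambda\}|\ge\mu_0$, then $|B_r(x)\cap\{|u-a_i|>\lambda\}|\ge cr^n$ for all $r\ge1$.
\end{lemma}

Together with \eqref{harnack}, this has the usual consequence. If $u^k$ are entire minimizing solutions, $R_k\to\infty$, and $u^k(R_k\,\cdot)\to a_i$ in $L^1$ on an open set, then the convergence is locally uniform on that set.

A partition $(E_i)_{i=1}^N$ of $\BR^n$ is \emph{minimizing} if it minimizes $\frac12\sum_i\mathrm{Per}(E_i)$ under compactly supported changes. The next proposition gathers known results.

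\begin{proposition}\label{prop:blowdown}
\begin{itemize}
\item[(a)] Let $u^k$ be entire minimizing solutions and $R_k\to\infty$. Along a subsequence, $u^k(R_k\,\cdot)\to\sum_ia_i\mathbf 1_{E_i}$ in $L^1_{loc}$, where $(E_i)$ is a minimizing partition and
\[
\frac\sigma2\sum_i\mathrm{Per}(E_i;B_1)\le\liminf_kR_k^{1-n}J(u^k,B_{R_k}).
\]
\item[(b)] Every entire minimizing solution has a blow-down limit that is a minimizing conical partition.
\item[(c)] If $n\le3$, every minimizing conical partition is given by $U_p^\infty$ for some regular family $p$.
\end{itemize}
\end{proposition}

Part (a) is the standard consequence of \eqref{energy} and Baldo's $\Gamma$-convergence theorem \cite{Baldo}; see also \cite{AFS,SS}. All surface tensions are equal by (P2). For (b), take a limit as in (a) and blow it down once more. The monotonicity formula and compactness for minimizing partitions (see \cite[Part IV]{Maggi}, \cite{LeM}) give a minimizing cone, and a diagonal argument shows that it is a blow-down limit of $u$. Part (c) is Taylor's theorem \cite{Taylor}, which is formulated for clusters in \cite[Theorem 1.1]{LeM}. In each of Taylor's three cones the complementary regions are pairwise adjacent, so they carry distinct phases.

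\section{The calibration and the explicit junction solutions}\label{sec:cal}

By adding variables, we assume in Sections \ref{sec:cal}--\ref{sec:decay} that $n\ge N$. A \emph{frame} is an orthonormal family $b=(b_1,\dots,b_N)$ in $\BR^n$. Given a frame and a map $v$ with values in $\BH$, put
\begin{gather*}
\bar v=\sum_iv_ib_i,\qquad \rho(v)=1-|v|^2=\sum_{i\ne j}v_iv_j,\\
\cN_i(v)=v_i(b_i-\bar v)=\sum_jv_iv_j(b_i-b_j),\qquad G_i[v]=\na v_i-\cN_i(v).
\end{gather*}
We identify an $N$-tuple of vectors $(M_i)$ with the $n\times n$ matrix $\sum_ib_i\otimes M_i$. Then $\na v$ is identified with $\na\bar v$, and
\[
\cN(v)=\sum_iv_ib_i\otimes b_i-\bar v\otimes\bar v=\sum_{i<j}v_iv_j(b_i-b_j)\otimes(b_i-b_j).
\]
This matrix is symmetric, and it is nonnegative when all $v_i\ge0$. Its trace is $\rho(v)$, so
\begin{equation}\label{trace}
\rho(v)=\dv\bar v-\tr G[v].
\end{equation}
Finally, define
\[
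Q(M)=\frac12|M|^2+\frac16\big((\tr M)^2-\tr(M^2)\big),\qquad
\Phi(v)=\frac13\sum_i\big(v_i^2+\rho(v)v_i\big)b_i .
\]
Note that $\frac13|M|^2\le Q(M)\le C|M|^2$.

\begin{lemma}\label{lem:cal}
For every frame and every $\BH$-valued map $v$,
\begin{equation}\label{cal}
Q(G[v])=\frac12|\na v|^2+W(v)+\frac16\big((\dv\bar v)^2-\tr((\na\bar v)^2)\big)-\dv\Phi(v).
\end{equation}
\end{lemma}

\begin{proof}
We expand $Q(G[v])=Q(\na v)-DQ(\cN):\na v+Q(\cN)$. By (P1), $Q(\cN)=\frac13|\cN|^2+\frac16\rho^2=W$. Also $DQ(\cN)=\frac23\cN+\frac13\rho\,\mathrm{Id}$, so
\[
DQ(\cN):\na v=\frac23\sum_iv_i(b_i-\bar v)\cdot\na v_i+\frac13\rho\dv\bar v=\dv\Phi(v).\qedhere
\]
\end{proof}

The last two terms in \eqref{cal} are a sum of $2\times2$ minors and a divergence. Their integrals do not change under compactly supported perturbations of finite energy. Thus $J$ and $\int Q(G[\cdot])$ have the same minimizers. In particular, for an entire minimizing solution $u$, any frame, and any Lipschitz map $v$ that equals $u$ on the boundary of a ball $B$,
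\begin{equation}\label{qmin}
\int_B|G[u]|^2\le C\int_B|G[v]|^2 .
\end{equation}

\begin{proposition}\label{prop:explicit}
For every regular family $p$ there is a frame with $G[U_p]=0$, and $U_p$ is an entire minimizing solution. Conversely, if $u$ has positive components and $G[u]=0$ in $\BR^n$, then $u=U_p(\cdot-x_0)$ with $I=\{1,\dots,N\}$ and $p_i=b_i-b_1$.
\end{proposition}

\begin{proof}
The linear isometry $a_i-a_j\mapsto p_i-p_j$ ($i,j\in I$) extends to a linear isometry of $\BR^N$ into $\BR^n$. So there is a frame with $b_i-b_j=p_i-p_j$ for $i,j\in I$. Differentiating \eqref{Up} gives $G[U_p]=0$, and minimality follows from \eqref{cal}. If variables were added to reach $n\ge N$, we apply \eqref{cal} to maps independent of them and obtain minimality in the original dimension.

Conversely, $G[u]=0$ gives $\na\log(u_i/u_1)=b_i-b_1$. These vectors are linearly independent for $i\geq2$, so the constants of integration can be absorbed in a translation.
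\end{proof}

From here to the end of Section \ref{sec:decay}, a \emph{minimizer} is an entire minimizing solution with positive components. We write $G=G[u]$ and define the \emph{excess}
\[
E(u,b,B_r(x))=r^{1-n}\int_{B_r(x)}|G|^2 .
\]
By \eqref{harnack}, (P1) and \eqref{energy},
\begin{equation}\label{basic}
|G_i|\le Cu_i,\qquad \int_{B_r(x)}\big(|G|^2+\rho(u)^2\big)\le Cr^{n-1}.
\end{equation}
The next lemma shows that $G_i$ is concentrated near the boundary of the $i$-th phase.

\begin{lemma}\label{lem:L1}
Let $u$ be a minimizer. For $0\le\zeta\in C_c^\infty(\BR^n)$,
\begin{equation}\label{kato}
\int\zeta|G_i|\le C\int\zeta\,u_i(1-u_i)|G|+C\int|\Delta\zeta||G_i| .
\end{equation}
Moreover, for all $x$ and $r>0$,
\begin{equation}\label{L1}
\Big(r^{1-n}\int_{B_r(x)}|G|\Big)^2\le C\min\{1,r\}\,E(u,b,B_{2r}(x)).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{ELi},
\begin{align*}
\Delta G_i={}&2(|u|^2-2u_i)\na u_i+4u_i\sum_ju_j\na u_j-2(|u|^2-u_i)\cN_i\\
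&+2\sum_j(\na u_i\cdot\na u_j)b_j+u_i\Delta\bar u .
\end{align*}
Substitute $\na u=\cN+G$. The terms without $G$ cancel, because $\sum_ju_j\cN_j=\cN\bar u$, $\cN\cN_i=u_i(\cN_i-\cN\bar u)$ and $\Delta\bar u=-2\cN\bar u$. What remains is
\[
\Delta G_i=2|u|^2G_i+2\cN G_i+4\sum_ju_iu_j(G_j-G_i)+2\sum_j(\na u_i\cdot G_j)b_j .
\]
Since $|u|^2\ge1/N$ and $\cN\ge0$, Kato's inequality and \eqref{harnack} give
\[
\Delta|G_i|\ge\frac2N|G_i|-Cu_i(1-u_i)|G| .
\]
This proves \eqref{kato}. For $r\le1$, \eqref{L1} is the Cauchy-Schwarz inequality. For $r>1$, \eqref{kato} with a standard cutoff gives
\[
\int_{B_r(x)}|G|\le C\big(\|\rho(u)\|_{L^2(B_{2r}(x))}+r^{\frac n2-2}\big)\|G\|_{L^2(B_{2r}(x))},
\]
and we conclude by \eqref{basic}.
\end{proof}

\begin{lemma}\label{lem:small}
Let $u^k$ be minimizers, let $b^k\to b$ be frames, and suppose $R_k\to\infty$ and $E(u^k,b^k,B_{R_k})\to0$. Then there are $c_i\in[-\infty,0]$ with $\max_ic_i=0$ such that, along a subsequence, $u^k(R_k\,\cdot)\to\sum_ia_i\mathbf 1_{\Om_i}$ in $L^1(B_1)$, where
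\[
\Om_i=\{x:\ b_i\cdot x+c_i>b_j\cdot x+c_j\ \ \forall j\ne i\}.
\]
The convergence is locally uniform in each $\Om_i\cap B_1$. For $i\ne j$,
\begin{equation}\label{mu}
R_k(u_i^ku_j^k)(R_kx)\,dx\rightharpoonup\mu_{ij}:=\tfrac1{\sqrt2}\,\cH^{n-1}\llcorner(\pa\Om_i\cap\pa\Om_j)\quad\text{in }B_1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $u^\infty$ be a limit given by Proposition \ref{prop:blowdown}(a). By \eqref{L1}, $R_kG[u^k](R_k\,\cdot)\to0$ in $L^1_{loc}(B_1)$. Hence the distribution $\na\bar u^\infty$ is symmetric and nonnegative in $B_1$, and $\bar u^\infty=\na f$ for a convex function $f$ with $f(0)=0$. Since $\na f\in\{b_1,\dots,b_N\}$ almost everywhere and $f$ is the supremum of the corresponding tangent planes, $f=\max_i(b_i\cdot x+c_i)$.

Uniform convergence follows from Lemma \ref{lem:density}. Finally, $u_iu_j=b_j\cdot(G_i-\na u_i)$ for $i\neq j$. So the nonnegative measures in \eqref{mu} converge to $-b_j\cdot\na\mathbf 1_{\Om_i}=\mu_{ij}$.
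\end{proof}

\section{Jacobi fields on the cone of a regular simplex}\label{sec:lin}

Fix a frame $b$ and a set $I$ of $m\ge2$ indices. For $K\subset I$ let
\[
F_K=\{x\in\BR^n:\ b_i\cdot x=\max_{j\in I}b_j\cdot x\ \text{ for all }i\in K\}.
\]
This is a convex cone of dimension $n+1-|K|$. We call the sets $F_{ij}$ \emph{faces} and the sets $F_{ijk}$ \emph{edges}. Put
\[
\Sigma=\bigcup F_{ij},\qquad Z=\bigcup F_{ijkl},\qquad S=F_I,\qquad \nu_{ij}=b_i-b_j .
\]
Then $S$ is a linear subspace and $\nu_{ij}$ is normal to $F_{ij}$. As before, $\mu_{ij}=2^{-1/2}\cH^{n-1}\llcorner F_{ij}$. Vectors are identified with $1$-forms. For a family $f=(f_{ij})$ with $f_{ji}=-f_{ij}$, integrals over $\Sigma$ are sums over the faces, and $\na f$ is the gradient along each face.

\begin{definition}
A \emph{Jacobi gradient} in $B_1$ is a family of tangential vector fields $\om_{ij}=-\om_{ji}\in L^2(F_{ij}\cap B_1)$ such that, as distributions in $B_1$,
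\begin{equation}\label{jacobi}
d\Big(\sum_{i<j}\om_{ij}\wedge\nu_{ij}\,\mu_{ij}\Big)=0,\qquad
\dv\Big(\sum_{j\ne i}\om_{ij}\,\mu_{ij}\Big)=0\quad\text{for each }i\in I .
\end{equation}
\end{definition}

\begin{proposition}\label{prop:lin}
For every Jacobi gradient $\om$ there is a skew-symmetric matrix $A$ such that
\[
\liminf_{r\to0}\ r^{1-n}\sum_{i<j}\int_{F_{ij}\cap B_r}|\om_{ij}-A\nu_{ij}|^2=0 .
\]
\end{proposition}

We first rewrite \eqref{jacobi} as a boundary value problem and prove that its solutions are locally Lipschitz.

\begin{lemma}\label{lem:pot}
A Jacobi gradient has the form $\om_{ij}=\na v_{ij}$, where the functions $v_{ij}=-v_{ji}\in H^1(F_{ij}\cap B_1)$ are harmonic, are smooth up to the edges away from $Z$, and satisfy
\begin{equation}\label{edge}
v_{ij}+v_{jk}+v_{ki}=0,\qquad\pa_\eta v_{ij}=\pa_\eta v_{jk}=\pa_\eta v_{ki}\qquad\text{on }F_{ijk}\setminus Z .
\end{equation}
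Here $\eta$ is the inner conormal of the face in question. Let $f=v$ or $f=\om$. If $f$ is locally bounded in an open set $O\subset B_1$, then $\na f\in L^2_{loc}(\Sigma\cap O)$ and
\begin{equation}\label{bochner}
\int_\Sigma\na|f|^2\cdot\na\varphi=-2\int_\Sigma\varphi|\na f|^2\qquad\text{for all }\varphi\in\mathrm{Lip}_c(O).
\end{equation}
\end{lemma}

\begin{proof}
\Step1 \emph{The sum condition.} Inside a face, \eqref{jacobi} says that $\om_{ij}$ is closed and divergence free. Since $F_{ij}\cap B_1$ is convex, $\om_{ij}=\na v_{ij}$ with $v_{ij}=-v_{ji}\in H^1$ harmonic. Near a point of $F_{ijk}\setminus Z$,
\[
d(v_{ij}\nu_{ij}\mu_{ij})=\om_{ij}\wedge\nu_{ij}\,\mu_{ij}+\tfrac1{\sqrt2}\,v_{ij}\,\eta_{ij}\wedge\nu_{ij}\,\cH^{n-2}\llcorner F_{ijk}.
\]
The $2$-form $\eta_{ij}\wedge\nu_{ij}$ is the same for the pairs $ij$, $jk$, $ki$. The first equation in \eqref{jacobi} therefore shows that the trace of $v_{ij}+v_{jk}+v_{ki}$ on $F_{ijk}\cap B_1$ is a constant $c_{ijk}$, alternating in its indices.

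We claim that $\gamma:=c_{jkl}-c_{ikl}+c_{ijl}-c_{ijk}$ vanishes for distinct $i,j,k,l$. Near a relative interior point of $F_{ijkl}$, each of the six adjacent faces is the product of a planar sector, with polar coordinates $(r,\theta)$, and of $F_{ijkl}$, with coordinate $y$. In $\gamma$ each of the six functions occurs twice, with opposite signs, on the two sides of its sector. Thus $\gamma^2\le Cr^2\sum\int|\om|^2d\theta$ for almost every $(r,y)$. Since $|\om|^2$ is integrable with respect to $r\,dr\,d\theta\,dy$, this forces $\gamma=0$.

Now fix $i_0\in I$, and subtract $c_{i_0ij}$ from $v_{ij}$ whenever $i_0\notin\{i,j\}$. By the claim, all the constants $c_{ijk}$ become zero.

\Step2 \emph{Reflection.} Near a point of $F_{ijk}\setminus Z$, use the same coordinates $(t,y)$ on the three faces, where $t\ge0$ is the distance to the edge. A smooth function $\varphi(t,y)$, placed on both $F_{ij}$ and $F_{ik}$, is the restriction of a smooth function on $\BR^n$. Testing the second equation in \eqref{jacobi} with it shows that $v_{ij}-v_{ki}$ satisfies the homogeneous Neumann condition weakly.

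So the differences of $v_{ij},v_{jk},v_{ki}$ extend to harmonic functions even in $t$, and their sum extends to a harmonic function odd in $t$. This gives smoothness and \eqref{edge}. It also shows that the sum of $|f|^2$ over the three faces is even in $t$, both for $f=v$ and for $f=\om$.

\Step3 \emph{Proof of \eqref{bochner}.} On each face $\Delta|f|^2=2|\na f|^2$, and by Step 2 the boundary terms cancel along the edges. Hence \eqref{bochner} holds when the support of $\varphi$ avoids $Z$. Since $Z$ has codimension two in $\Sigma$, there are logarithmic cutoffs $0\le\chi_\e\le1$, vanishing near $Z$, with $\chi_\e\to1$ off $Z$ and $\int_{\Sigma\cap B_1}|\na\chi_\e|^2\to0$. Testing with $\varphi^2\chi_\e^2$ gives $\na f\in L^2_{loc}$. Testing with $\varphi\chi_\e$ then gives \eqref{bochner}.
\end{proof}

The case of four phases requires an eigenvalue computation (compare \cite{CES}). Let $\Lambda=\Sigma\cap S^\perp\cap\pa B_1$. For $m=4$, it consists of six arcs of length $\ell=\arccos(-1/3)$ joining four vertices. Call a family $g_{ij}=-g_{ji}$ of $H^1$ functions on these arcs \emph{compatible} if $g_{ij}+g_{jk}+g_{ki}=0$ at each vertex $\Lambda\cap F_{ijk}$.

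\begin{lemma}\label{lem:tetra}
Let $m=4$. If $g$ is compatible and is $L^2$-orthogonal to the compatible families that are constant on each arc, then $\int_\Lambda|g'|^2\ge\int_\Lambda|g|^2$.
\end{lemma}

\begin{proof}
Otherwise there is an eigenfunction $g\ne0$ with $-g''=\lambda^2g$ and $0<\lambda<1$. By the natural boundary condition, the inner derivatives of $g_{ij},g_{jk},g_{ki}$ at the vertex $ijk$ have a common value $d_{ijk}$, alternating in its indices. Solving the equation on the arc from $ijk$ to $ijl$ shows that, at the vertex $ijk$,
\[
\lambda\sin(\lambda\ell)\,g_{ij}=d_{ijk}\cos(\lambda\ell)+d_{ijl}.
\]
Put $D_l=\mathrm{sgn}(ijkl)\,d_{ijk}$. Then $D\ne0$, because $\sin(\lambda\ell)\ne0$. Summing cyclically over $i,j,k$ gives $3\cos(\lambda\ell)D_l=D_i+D_j+D_k$. The adjacency matrix of the complete graph on four vertices has eigenvalues $3$ and $-1$. So $\cos(\lambda\ell)\in\{1,-1/3\}$, which is impossible for $0<\lambda<1$.
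\end{proof}

\begin{lemma}\label{lem:bounded}
Every Jacobi gradient is locally bounded in $B_1$, and
\begin{equation}\label{sup}
\|\om\|_{L^\infty(\Sigma\cap B_{1/2})}\le C\|\om\|_{L^2(\Sigma\cap B_1)}.
\end{equation}
\end{lemma}

\begin{proof}
Jacobi gradients form a closed subspace of $L^2$. By the closed graph theorem it suffices to prove local boundedness, and constants in this proof may depend on $\om$. We argue by induction on $m$. For $m\le3$ the set $Z$ is empty and Lemma \ref{lem:pot} applies. Let $m\ge4$ and $q=m-2$.

\Step1 \emph{Reduction to an integral bound.} Near a point outside $S$, the set $\Sigma$ agrees with a cone of the same kind, centered at that point, with fewer phases. So $\om$ and $v$ are locally bounded off $S$. Write points of $\Sigma$ as $x=r\theta+y$ with $\theta\in\Lambda$ and $y\in S$; the area element is $r^{q-1}dr\,d\theta\,dy$. It is enough to prove that, near each point of $S\cap B_1$,
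\begin{equation}\label{avg}
r^{1-n}\int_{\Sigma\cap B_{r/4}(r\theta+y)}|\om|^2\le C .
\end{equation}
Indeed, cover $\Lambda$ by finitely many balls $B_{t/2}(\theta)$, with $t\le1/4$, such that the inductive hypothesis applies in $B_t(\theta)$. Then the rescaled estimate \eqref{sup} and \eqref{avg} bound $\om$.

\Step2 \emph{Means over $\Lambda$.} For $(z,y)$ in the unit ball of $\BR^q\times S$, put $r=|z|$ and
\[
M_f(z,y)=\Big(\int_\Lambda|f(r\theta+y)|^2d\theta\Big)^{1/2}.
\]
Use test functions $\varphi(r,y)$ in \eqref{bochner}. On $\{z\ne0\}$ we obtain
\begin{equation}\label{mean}
\frac12\Delta M_f^2=\int_\Lambda|\na f|^2d\theta\ge|\na M_f|^2+\frac1{r^2}\int_\Lambda|\na_\theta f|^2d\theta .
\end{equation}
Considering $(M_f^2+\e)^{1/2}$ and letting $\e\to0$, we see that $M_v$ and $M_\om$ are subharmonic on $\{z\ne0\}$. Now $M_v\in H^1$, and $\{z=0\}$ has zero capacity because $q\ge2$. Hence $M_v$ is subharmonic in the whole ball, and so it is locally bounded. For the same reason, $\Delta M_v^2=2M_\om^2$ holds across $\{z=0\}$.

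\Step3 \emph{The case $q\ge3$.} The function $\Gamma_\e=(r^2+\e^2)^{(2-q)/2}$ is superharmonic. For a cutoff $\zeta\ge0$,
\[
2\int\zeta\Gamma_\e M_\om^2\le\int M_v^2\,(2\na\zeta\cdot\na\Gamma_\e+\Gamma_\e\Delta\zeta)\le C
\]
uniformly in $\e$. Thus $r^{2-q}M_\om^2\in L^1_{loc}$. By Cauchy-Schwarz, on compact sets,
\[
\int_{\{r<\e\}}M_\om=o(\e^{q-1})=o(\e^2).
\]
Cutting off at distance $\e$ from $\{z=0\}$ now shows that $M_\om$ is subharmonic in the whole ball. It is therefore locally bounded, which gives \eqref{avg}.

\Step4 \emph{The case $q=2$.} Here $Z=S$. Let $(g^\beta)$ be an orthonormal basis of the compatible families that are constant on each arc. Set
\[
h_\beta(z,y)=\int_\Lambda v(r\theta+y)\,g^\beta\,d\theta,\qquad v^\perp=v-\sum_\beta h_\beta g^\beta .
\]
By \eqref{edge}, $\int_\Lambda g^\beta\pa_\theta^2v=0$, so $h_\beta$ is harmonic on $\{z\ne0\}$. It is locally bounded by Step 2, and hence extends smoothly across $\{z=0\}$.

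The family $v^\perp$ is harmonic on the faces and satisfies \eqref{edge}, so \eqref{bochner} and \eqref{mean} hold for it off $S$. By Lemma \ref{lem:tetra}, $M=M_{v^\perp}$ satisfies $\Delta M\ge M/r^2$ on $\{z\ne0\}$. Consequently $Mz_1/r$ is subharmonic on $\{z_1>0\}$. It is locally bounded, and it vanishes continuously on $\{z_1=0\}$ outside the polar set $\{z=0\}$. Comparison with a harmonic function in a half-ball gives $Mz_1/r\le Cz_1$, that is, $M\le Cr$ locally.

The Caccioppoli inequality that follows from \eqref{bochner} now bounds the mean of $|\na v^\perp|^2$ over $\Sigma\cap B_{r/4}(r\theta+y)$. Since the $h_\beta$ are smooth, \eqref{avg} follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lin}]
Let $h(r)=\int_{\Sigma\cap\pa B_1}|\om(r\theta)|^2d\theta$. By Lemma \ref{lem:bounded}, $h$ is bounded near $0$, and \eqref{bochner} with radial test functions gives
\[
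rh'(r)=2r^{3-n}\int_{\Sigma\cap B_r}|\na\om|^2 .
\]
The right side must therefore tend to zero along a sequence $r\to0$. By the Poincar\'e inequality on each face, along a subsequence $\om(r\,\cdot)$ converges in $L^2(\Sigma\cap B_1)$ to a Jacobi gradient $\om^0$ that is constant on each face.

Apply \eqref{edge} to $\om^0$. The components of $\om^0_{ij},\om^0_{jk},\om^0_{ki}$ along $F_{ijk}$ sum to zero. Their conormal components are equal, and the three conormals sum to zero. Hence $\om^0_{ij}+\om^0_{jk}+\om^0_{ki}=0$, and there is a linear map $A$ on $V=\mathrm{span}\{\nu_{ij}\}$ with $A\nu_{ij}=\om^0_{ij}$.

Since $\om^0_{ij}$ is tangential, $\xi\cdot A\xi=0$ for every $\xi=\nu_{ij}$. By polarization this holds for all $\xi\in V$. So $A$ extends to a skew-symmetric map of $\BR^n$.
\end{proof}

\section{Decay of the excess}\label{sec:decay}

Write $E(u,r)=\min_bE(u,b,B_r)$, the minimum being taken over all frames. The goal of this section is the following estimate.

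\begin{proposition}\label{prop:decay}
There are $\e_*,\theta_*,r_*>0$ with the following property. If $u$ is a minimizer, $r\ge r_*$ and $E(u,r)\le\e_*$, then
\[
E(u,\theta r)\le\frac12E(u,r)\qquad\text{for some }\theta\in[\theta_*,\tfrac12].
\]
\end{proposition}

\subsection{Linearization.}
A \emph{blow-up sequence} consists of minimizers $u^k$, frames $b^k\to b$, radii $R_k\to\infty$ and positive numbers $\delta_k\to0$ such that
\[
\sup_k\delta_k^{-2}E(u^k,b^k,B_{R_k})<\infty
\]
and the conclusion of Lemma \ref{lem:small} holds with every $c_i\in\{0,-\infty\}$. The limit interface is then the cone $\Sigma$ of Section \ref{sec:lin} with $I=\{i:c_i=0\}$; it is empty if $|I|=1$. We have $\mu_{ij}=0$ unless $i,j\in I$.

We drop the index $k$ from $u^k$ and from $G$, which is computed in the frame $b^k$. For a quantity $f$ built from $u^k$, write
\[
\langle f\rangle(x)=\delta_k^{-1}R_k\,f(R_kx).
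\]
By \eqref{L1}, $\langle G\rangle$ is bounded in $L^1_{loc}(B_1)$. Also $\delta_k^{-1}\langle|G|^2\rangle$ is bounded in $L^1(B_1)$. Passing to a subsequence, we assume that both converge weakly as measures in $B_1$, and we call the second limit $\mathbf e$.

\begin{lemma}\label{lem:linearize}
For a blow-up sequence, $\langle G_i\rangle\rightharpoonup\sum_{j\ne i}\gamma_{ij}\mu_{ij}$ with $\gamma_{ij}=-\gamma_{ji}\in L^2(\mu_{ij};\BR^n)$. The tangential parts $\om_{ij}$ of $\gamma_{ij}$ form a Jacobi gradient, and
\begin{equation}\label{curl}
\Big\langle\sum_iG_i\wedge b_i^k\Big\rangle\rightharpoonup\sum_{i<j}\om_{ij}\wedge\nu_{ij}\,\mu_{ij}.
\end{equation}
\end{lemma}

\begin{proof}
Constants in this proof may depend on the sequence.

\Step1 \emph{The limit and the first equation.} Let $0\le\zeta\in C_c^\infty(B_1)$. By Cauchy-Schwarz and \eqref{mu}, for $i\ne j$,
\begin{equation}\label{CS1}
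\limsup_k\int\zeta\,\langle u_iu_j|G|\rangle\le C\|\zeta\|_{L^2(\mu_{ij})} .
\end{equation}
Apply \eqref{kato} with $\zeta(\cdot/R_k)$. The last term there carries a factor $R_k^{-2}$, so
\begin{equation}\label{CS2}
\limsup_k\int\zeta\,\langle|G_i|\rangle\le C\sum_{j\ne i}\|\zeta\|_{L^2(\mu_{ij})} .
\end{equation}
The Riesz representation theorem gives the densities $\gamma_{ij}$. They are antisymmetric because $\sum_iG_i=0$. This proves \eqref{curl}. Since $\cN$ is symmetric, $\sum_iG_i\wedge b_i^k=d\bar u$ is closed, and the first equation in \eqref{jacobi} follows.

\Step2 \emph{The stress tensor.} The map $u$ is a smooth critical point of $\int Q(G[\cdot])$. By inner variations, for every constant vector $\xi$,
\[
\dv\Big(\sum_j(\xi\cdot\na u_j)P_j-Q(G)\xi\Big)=0,
\]
where
\[
P_j=\frac{\pa Q}{\pa G_j}=G_j+\frac13(\tr G)\,b_j^k-\frac13\sum_l(G_l\cdot b_j^k)\,b_l^k .
\]
Taking $\xi=b_i^k$ and inserting $\na u=\cN+G$, we get
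\[
\dv\Big(\sum_{j\ne i}u_iu_j(P_i-P_j)+O(|G|^2)\Big)=0 .
\]
We have $\langle|G|^2\rangle\to0$ in $L^1$. By \eqref{CS1}, along a subsequence $\langle u_iu_j(P_i-P_j)\rangle\rightharpoonup T_{ij}\mu_{ij}$ with $T_{ij}\in L^2(\mu_{ij})$. Hence
\begin{equation}\label{divT}
\dv\Big(\sum_{j\ne i}T_{ij}\mu_{ij}\Big)=0 .
\end{equation}
It remains to show that $T_{ij}=\frac13\om_{ij}$.

\Step3 \emph{Identification of $T_{ij}$.} Work in a ball $O\subset B_1$ that meets $F_{ij}$ and no other face. Testing \eqref{divT} with $\varphi(x)\,\nu_{ij}\cdot x$ shows that $T_{ij}$ is tangential.

Write $f\simeq g$ if $\langle f-g\rangle\to0$ in $L^1_{loc}(O)$. Let $l\ne i,j$. By \eqref{CS1} and \eqref{CS2},
\[
u_l(1-u_l)|G|\simeq0,\qquad G_l\simeq0 .
\]
Next apply \eqref{kato} with the test function $u_l\,\zeta(\cdot/R_k)$. By \eqref{harnack}, its Laplacian is bounded by $Cu_l(1-u_l)+C/R_k$. This gives $u_lG_i\simeq0$.

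With $\nu=\nu_{ij}$, it follows that $G_j\simeq-G_i$ and $\tr G\simeq G_i\cdot\nu$. Therefore $P_i-P_j\simeq2G_i$, and
\begin{equation}\label{Tlim}
\langle2u_i(1-u_i)G_i\rangle\rightharpoonup T_{ij}\mu_{ij}\quad\text{in }O.
\end{equation}
The definition of $G_i$ gives
\begin{align*}
du_i\wedge G_i&=u_i(b_i^k-\bar u)\wedge G_i\simeq u_i(1-u_i)\,\nu\wedge G_i,\\
dG_i&=(b_i^k-\bar u)\wedge G_i+u_i\sum_lG_l\wedge b_l^k\simeq(1-2u_i)\,\nu\wedge G_i .
\end{align*}
Hence
\[
d\big((1-2u_i)G_i\big)\simeq\big(1-6u_i(1-u_i)\big)\,\nu\wedge G_i .
\]
Since $\langle df\rangle=R_k^{-1}d\langle f\rangle$, the rescaled left side tends to zero in distributions. By \eqref{Tlim} we get $\nu\wedge(\gamma_{ij}-3T_{ij})=0$, that is, $\om_{ij}=3T_{ij}$.
\end{proof}

\subsection{A smoothing operator.}
Let $\kappa=1/(8L+16)$, with $L$ from \eqref{harnack}. Fix an even function $0\le\phi\in C_c^\infty(B_\kappa)$ of integral one. For a minimizer $u$, a frame $b$ and $s\ge0$, define
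\begin{gather*}
\psi_i(z,s)=\log u_i(z+sb_i)-\int_0^s\big(1-u_i(z+tb_i)\big)\,dt,\\
w_i(x,s)=\int\psi_i(x+s\xi,s)\,\phi(\xi)\,d\xi,\qquad
\tilde u_i(x,s)=\frac{e^{w_i(x,s)}}{\sum_je^{w_j(x,s)}} .
\end{gather*}
Thus $\psi_i$ reads $\log u_i$ at a point displaced towards the $i$-th phase and transports it back using the equation $G=0$. Clearly $\tilde u(\cdot,0)=u$. Put
\[
H_i=\na u_i-\pa_{b_i}\bar u=G_i-\sum_j(G_j\cdot b_i)b_j .
\]
Up to sign, $H_i$ is the contraction of the $2$-form $\sum_jG_j\wedge b_j$ with $b_i$. From $\na\log u_i=b_i-\bar u+G_i/u_i$ we obtain
\begin{equation}\label{dpsi}
\begin{split}
\na_z\psi_i&=b_i-\bar u(z)+\frac{G_i}{u_i}(z+sb_i)+\int_0^sH_i(z+tb_i)\,dt,\\
\pa_s\psi_i&=b_i\cdot\frac{G_i}{u_i}(z+sb_i).
\end{split}
\end{equation}
The next lemma compensates for the denominators in \eqref{dpsi}.

\begin{lemma}\label{lem:ratio}
There are $\e_0,C>0$ such that $E(u,b,B_{2s}(x))\le\e_0$ implies
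\[
\tilde u_i(x,s)\le C\,u_i(y)\qquad\text{for all }i\text{ and all }y\in B_{\kappa s}(x+sb_i).
\]
\end{lemma}

\begin{proof}
Suppose not. After rigid motions we have $x=0$, a fixed frame $b$, a fixed index $i$, and sequences $u^k,s_k,y_k$ with
\[
E(u^k,b,B_{2s_k})\to0,\qquad \tilde u_i^k(0,s_k)/u_i^k(y_k)\to\infty .
\]
Each $\log u^k_j$ is $L$-Lipschitz, so this ratio is at most $e^{Cs_k}$. Hence $s_k\to\infty$, and Lemma \ref{lem:small}, rescaled, applies to $u^k(s_k\,\cdot)$ in $B_2$. Let $c_j$ and $\Om_j$ describe the limit. For $|\xi|\le\kappa$ and $j\ne l$,
\begin{equation}\label{geom}
|(b_j-b_l)\cdot(\xi+tb_j)-t|<2\kappa .
\end{equation}

If $c_i\ge-\frac12$, then \eqref{geom} gives $\overline{B_\kappa(b_i)}\subset\Om_i$. So $u^k_i(y_k)\to1$, a contradiction.

If $c_i<-\frac12$, choose $j$ with $c_j=0$. By \eqref{geom}, $\xi+tb_j\in\Om_j$ for $2\kappa\le t\le1$, and $\xi+tb_i\notin\overline{\Om_i}$ for $0\le t\le\frac12-2\kappa$. Therefore
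\begin{align*}
w_j(0,s_k)&\ge-(2\kappa+o(1))s_k,\\
w_i(0,s_k)&\le\log u_i^k(y_k)+2L\kappa s_k-\big(\tfrac12-2\kappa-o(1)\big)s_k .
\end{align*}
Since $(2L+4)\kappa=\frac14$, we get $\tilde u_i^k(0,s_k)\le e^{w_i-w_j}\le u_i^k(y_k)$ for large $k$. This is again a contradiction.
\end{proof}

\subsection{The energy comparison.}

\begin{lemma}\label{lem:compare}
There is $C_1=C_1(n,N)$ such that, for every blow-up sequence and every $r\in(0,1)$ with $\mathbf e(\pa B_r)=0$,
\[
\mathbf e(B_r)\le C_1\int_{\Sigma\cap B_r}|\om|^2 .
\]
\end{lemma}

\begin{proof}
In Steps 1--3 we fix $k$ and write $u=u^k$, $b=b^k$ and $R=rR_k$.

\Step1 \emph{Smoothing with a variable radius.} In $B_R$ let $s(x)=(R-|x|)/20$, $w_i(x)=w_i(x,s(x))$ and $\tilde u(x)=\tilde u(x,s(x))$. By \eqref{dpsi} and $\int\xi\phi=0$, for $x\ne0$,
\[
\na w_i=b_i-\beta+X_i+Y_i .
\]
Here $\beta$ does not depend on $i$, and
\begin{align*}
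X_i(x)&=\int\big(\mathrm{Id}+\na s\otimes(\xi+b_i)\big)\frac{G_i}{u_i}\big(x+s(\xi+b_i)\big)\,\phi(\xi)\,d\xi,\\
Y_i(x)&=s^{1-n}\int K_{i,x}\Big(\frac{y-x}s\Big)H_i(y)\,dy,\\
K_{i,x}(\xi)&=\int_0^1\big(\mathrm{Id}+\na s(x)\otimes(\xi-tb_i)\big)\,\phi(\xi-tb_i)\,dt .
\end{align*}
The kernels $K_{i,x}$ are supported in $B_2$ and uniformly bounded in $C^1$. Since $\na\tilde u_i=\sum_j\tilde u_i\tilde u_j(\na w_i-\na w_j)$,
\begin{equation}\label{Gtilde}
G_i[\tilde u]=\sum_j\tilde u_i\tilde u_j(X_i-X_j+Y_i-Y_j).
\end{equation}
Let $g(x)=s^{1-n}\int_{B_{2s}(x)}|G|$. By \eqref{basic} and \eqref{L1}, $|X_i|\le C$ and $|Y_i|\le Cg\le C$. So $|\na\tilde u|\le C$ in $B_R$, and $\tilde u=u$ on $\pa B_R$.

\Step2 \emph{Good balls.} Take a Whitney covering of $B_R$ by balls $B_\alpha=B_{s_\alpha}(x_\alpha)$, with $s_\alpha=s(x_\alpha)$, such that the balls $B_\alpha^*=B_{6s_\alpha}(x_\alpha)\subset B_R$ have overlap bounded in terms of $n$. We choose it to be the dilation by $R_k$ of one fixed covering of $B_r$. Put
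\[
e_\alpha=s_\alpha^{1-n}\int_{B^*_\alpha}|G|^2 .
\]
For $x\in B_\alpha$ we have $B_{4s(x)}(x)\subset B_\alpha^*$, so \eqref{L1} gives
\begin{equation}\label{g}
g(x)^2\le C\min\{1,s_\alpha\}\,e_\alpha .
\end{equation}

Call $B_\alpha$ \emph{good} if $e_\alpha\le\e_1$, where $\e_1=\e_1(n,N)$ is small. On a good ball, Lemma \ref{lem:ratio} gives $\tilde u_i|X_i|\le Cg/s$. So \eqref{Gtilde} yields
\begin{equation}\label{pointwise}
|G[\tilde u]|\le C\,\frac gs+C\rho(\tilde u)|Y| .
\end{equation}
Integrate \eqref{trace} for $\tilde u$ over $B_\alpha$ and use \eqref{g} and \eqref{pointwise}. This gives
\[
\int_{B_\alpha}\rho(\tilde u)\le Cs_\alpha^{n-1}+C\sqrt{\e_1}\int_{B_\alpha}\rho(\tilde u).
\]
We fix $\e_1$ so that the last term can be absorbed. Squaring \eqref{pointwise} and using $\rho^2\le\rho$, we conclude that on every good ball
\begin{equation}\label{good}
\int_{B_\alpha}|G[\tilde u]|^2\le Cs_\alpha^{n-1}\Big(\frac{e_\alpha}{1+s_\alpha}+\sup_{B_\alpha}|Y|^2\Big)\le C\int_{B_\alpha^*}|G|^2 .
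\end{equation}

\Step3 \emph{Bad balls.} Since $G$ is bounded, $e_\alpha\le Cs_\alpha$. So the remaining balls, which we call bad, have $s_\alpha\ge c>0$. Let $D$ be their union, let $\chi=\min\{1,\dist(\cdot,D)\}$, with $\chi=1$ if $D=\emptyset$, and set
\[
v=\chi\tilde u+(1-\chi)u .
\]
Then $|\na v|\le C$, and $v=u$ on $D\cup\pa B_R$. Moreover,
\[
|\{0<\chi<1\}|\le C\sum_{\rm bad}s_\alpha^{n-1}\le\frac C{\e_1}\sum_{\rm bad}\int_{B_\alpha^*}|G|^2 .
\]
The comparison \eqref{qmin} now gives
\begin{equation}\label{sum}
\int_{B_R}|G|^2\le C\sum_{\rm good}\int_{B_\alpha}|G[\tilde u]|^2+C\sum_{\rm bad}\int_{B_\alpha^*}|G|^2 .
\end{equation}

\Step4 \emph{Passage to the limit.} Divide \eqref{sum} by $\delta_k^2R_k^{n-1}$ and fix a small $\tau>0$. By \eqref{good} and bounded overlap, the balls with $s_\alpha<\tau R_k$ contribute at most $C\mathbf e(\overline{B_r}\setminus B_{r-26\tau})$ in the limit.

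The other balls form a finite family that is independent of $k$ after rescaling. For each of them $e_\alpha=O(\delta_k^2)$ and $s_\alpha\to\infty$. So they are good for large $k$, and the term $e_\alpha/(1+s_\alpha)$ in \eqref{good} contributes nothing in the limit.

Let $\hat s_\alpha=s_\alpha/R_k$ and $\hat B_\alpha^*=B^*_\alpha/R_k$. By \eqref{curl}, $\langle H_i\rangle$ converges weakly to a measure bounded by $C|\om|\,\cH^{n-1}\llcorner\Sigma$. For $x\in B_\alpha$, the quantity $Y_i(x)/\delta_k$ is the integral of $\langle H_i\rangle$ against a kernel supported in $\hat B_\alpha^*$ and bounded by $C\hat s_\alpha^{1-n}$. These kernels are equicontinuous as $x$ and $k$ vary. Hence
\[
\limsup_k\ \hat s_\alpha^{n-1}\delta_k^{-2}\sup_{B_\alpha}|Y|^2\le C\hat s_\alpha^{1-n}\Big(\int_{\Sigma\cap\hat B_\alpha^*}|\om|\Big)^2\le C\int_{\Sigma\cap\hat B_\alpha^*}|\om|^2 .
\]
Summing over $\alpha$ gives
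\[
\mathbf e(B_r)\le C\,\mathbf e(\overline{B_r}\setminus B_{r-26\tau})+C\int_{\Sigma\cap B_r}|\om|^2 ,
\]
with $C=C(n,N)$. Letting $\tau\to0$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:decay}]
If the statement is false, there are minimizers $u^k$ and radii $r_k\to\infty$ such that $\delta_k^2:=E(u^k,r_k)\to0$ and
\begin{equation}\label{contra}
E(u^k,\theta r_k)>\frac12\delta_k^2\qquad\text{for all }\theta\in[\tfrac1k,\tfrac12].
\end{equation}
In particular $\delta_k>0$. After orthogonal changes of coordinates, one frame $b$ attains $E(u^k,r_k)$ for every $k$.

Apply Lemma \ref{lem:small}. The phases with $c_i<0$ do not meet some ball $B_t$, $0<t\le1$. So, with $R_k=tr_k$ and along a subsequence, $(u^k,b,R_k,\delta_k)$ is a blow-up sequence. Let $\om$ be its Jacobi gradient, and let $A$ be given by Proposition \ref{prop:lin}. If $\Sigma=\emptyset$, take $A=0$.

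Consider the frames $b_i^k=e^{\delta_kA}b_i$. Passing from $b$ to $b^k$ changes $G_i$ by
\[
-\delta_k\sum_ju_iu_j\big(A+O(\delta_k)\big)(b_i-b_j).
\]
By \eqref{basic} and \eqref{mu}, $(u^k,b^k,R_k,\delta_k)$ is again a blow-up sequence, with Jacobi gradient $\om'_{ij}=\om_{ij}-A\nu_{ij}$. Let $\mathbf e'$ be its limit measure, along a further subsequence. By Proposition \ref{prop:lin} there is $r\in(0,\frac12)$ with
\[
C_1r^{1-n}\int_{\Sigma\cap B_r}|\om'|^2<\frac14 .
\]
This is an open condition on $r$, so we may also assume $\mathbf e'(\pa B_r)=0$. Lemma \ref{lem:compare} gives
\[
\limsup_k\delta_k^{-2}E(u^k,rtr_k)\le r^{1-n}\mathbf e'(B_r)<\frac14 ,
\]
which contradicts \eqref{contra}.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{rigid}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
The minimality of $U_p$ is part of Proposition \ref{prop:explicit}. Let $u$ be as in the statement. Its components with index in $I$ are positive. By Remark \ref{rmk:red} we may discard the components that vanish identically; if only one component remains, $u$ is constant and we are done. We then add variables so that $n\ge N$. The hypothesis on the blow-down limit is preserved.

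\Step1 \emph{The excess is small at the scales $R_k$.} Choose a frame with $G[U_p]=0$. Both $u(R_k\,\cdot)$ and $U_p(R_k\,\cdot)$ are bounded and converge to $U_p^\infty$. With \eqref{basic}, this gives
\[
\int_{B_{2R_k}}\big(|u-U_p|^2+|G[u]|^2\big)=o(R_k^n).
\]
Hence there is $t_k\in[R_k,2R_k-1]$ such that the same integral over $B_{t_k+1}\setminus B_{t_k}$ is $o(R_k^{n-1})$.

Let $\chi=\min\{1,(|x|-t_k)_+\}$ and $v=\chi u+(1-\chi)U_p$. Then $G[v]=0$ in $B_{t_k}$, and $|G[v]|\le|G[u]|+C|u-U_p|$ in the annulus. By \eqref{qmin} in $B_{t_k+1}$, we get $E(u,R_k)\to0$.

\Step2 \emph{The defect vanishes.} For large $k$, apply Proposition \ref{prop:decay} repeatedly, starting from $R_k$, until the radius falls below $r_*$. We reach a radius $r\in[\theta_*r_*,r_*)$ with $E(u,r)\le E(u,R_k)$. Therefore
\[
E(u,\theta_*r_*)\le\theta_*^{1-n}E(u,R_k)\to0 .
\]
So $G[u]=0$ in $B_{\theta_*r_*}$ for some frame, and then in all of $\BR^n$ by analyticity.

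By Proposition \ref{prop:explicit}, $u=U_{p'}(\cdot-x_0)$ for a regular family $p'$. Comparing blow-down limits gives $U_{p'}^\infty=U_p^\infty$. Thus $p$ and $p'$ have the same index set and the same differences $p_i-p_j$, which means that $U_{p'}=U_p$. Since $U_p$ does not depend on the added variables, $x_0$ can be taken in the original space.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Proposition \ref{prop:blowdown}, $u$ has a blow-down limit that is a minimizing conical partition, with interface $\mathcal C$ of density at most $\frac32$. If $\mathcal C$ is empty or a hyperplane, Theorem \ref{rigid} applies.

Otherwise we use the standard dimension reduction. As long as the cone has a singular point outside its subspace of translation invariance, we replace it by a tangent cone at that point. By the monotonicity formula, each such step strictly lowers the density. The process ends with $\mathcal C_0\times\BR^{n-l}$, where $2\le l\le7$ and $\mathcal C_0\subset\BR^l$ is a minimizing cone that is singular exactly at the origin.

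If $l\ge3$, the link of $\mathcal C_0$ is a smooth closed minimal hypersurface of $\mathbb S^{l-1}$, and it is connected by Frankel's theorem. Then $\mathcal C_0$ bounds a perimeter-minimizing set, and it is a hyperplane by Simons' theorem \cite{Simons}. This is a contradiction.

Hence $l=2$, and by Proposition \ref{prop:blowdown}(c) $\mathcal C_0$ is the triod, which has density $\frac32$. No reduction step can therefore have occurred. So the blow-down limit is $U_p^\infty$ with $|I|=3$, and Theorem \ref{rigid} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The maps $U_p(\cdot-x_0)$ are minimizing by Proposition \ref{prop:explicit}. Conversely, let $n\le3$ and let $u$ be an entire minimizing solution. By Proposition \ref{prop:blowdown}(b) and (c), some blow-down limit of $u$ equals $U_p^\infty$ for a regular family $p$. Theorem \ref{rigid} then gives $u=U_p(\cdot-x_0)$.
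\end{proof}

\end{document}
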